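\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{EG}[Thm]{Example}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Minimal surfaces of unbounded genus spanning two circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact embedded minimal surfaces in $\RR^3$, of unbounded genus, whose common boundary is a fixed pair of round circles. The circles may be linked or unlinked, and their planes may meet at any angle. The surfaces are non-orientable. In particular, a connected minimal surface bounded by two convex planar curves need not be an annulus.
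\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview and motivation}
Let $\Gamma_1$ and $\Gamma_2$ be disjoint smooth strictly convex curves, lying in two planes of $\RR^3$ which meet in a line $Z$. Suppose that both curves are symmetric about $Z$, and that the flat discs $D_1$, $D_2$ which they bound intersect. Two concentric circles of different radii in distinct planes form such a pair, and so do two linked circles with centers on $Z$. We construct a sequence of compact connected minimal surfaces $M_h$ with boundary $\Gamma_1\cup\Gamma_2$ such that:

\begin{itemize}
\item Each $M_h$ is smoothly embedded, up to and including the boundary.
\item The genus of $M_h$ tends to infinity, and $M_h$ is non-orientable for large $h$.
\item The area of $M_h$ is less than that of $D_1\cup D_2$, and $M_h$ converges to $D_1\cup D_2$.
\end{itemize}

The surfaces are invariant under the half-turn about $Z$. We describe them by two-valued harmonic maps from a rectangle, called twisted maps (Definition \ref{twisted}), whose branch points correspond to cross-caps. Letting $h$ branch points slide along the segment $D_1\cap D_2$ gives an $h$-parameter min-max problem (Definition \ref{sweepout}). Its value lies below the area of the two discs and tends to that area as $h$ grows. We show that the value is the area of an embedded minimal surface, and that such a surface can have nearly the area of the discs only if its genus is large (Theorem \ref{main} and Section \ref{limit}).

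The motivation is Meeks' question: is every compact connected minimal surface bounded by two convex planar curves an annulus? It is recorded in this generality in Ghomi's list \cite{Gh}. For curves in parallel planes, and more generally for \emph{extremal} pairs (those lying on the boundary of their convex hull), it is known as the convex curve conjecture \cite{MW, MP}. In that setting the minimal annuli were studied by Shiffman \cite{Sh} and by Meeks and White \cite{MW}. Schoen \cite{Sc} proved the conjecture for curves in parallel planes with two common planes of symmetry, and Traizet \cite{Tr} proved it for parallel planes which are close together. The argument of Ekholm, White and Wienholtz \cite{EWW} shows that a connected minimal surface bounded by two convex curves is embedded, and it yields a genus bound for each fixed extremal pair (see \cite{MP}).

Our result answers the general question in the negative, and shows that no genus bound exists even for a fixed pair of circles. The pairs which we treat are not extremal and the surfaces of positive genus are not orientable. So we make no claim about the conjecture for extremal pairs, or about the question for orientable surfaces.

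Continua of minimal surfaces spanning several coaxial circles were found by Morgan \cite{Mo}, with four circles, and by Gulliver and Hildebrandt \cite{GH}, with three. Closest to our result is the theorem of Bernstein and Ketover \cite{BK} that a great circle in $S^3$ bounds embedded non-orientable minimal surfaces of unbounded genus. In these examples the boundary has a continuous group of symmetries, whereas we use a single involution. One may picture $M_h$ as a desingularization of $D_1\cup D_2$ by a Scherk tower, in the sense of Kapouleas \cite{Ka}, but the proof involves no gluing.

The tools are the Dirichlet integral approach to the Plateau problem \cite{Co} and its Morse theory for varying topological type \cite{JS}, the passage from energy to area by a change of conformal structure, as in the min-max constructions of \cite{CM, Zh}, Allard's first variation estimate near a boundary \cite{Al}, and the density estimate of \cite{EWW}.

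\subsection{Conventions}
We write $\RR^3=\CC\times\RR$ with coordinates $(w,z)$, and call $z$ the height. The axis is $Z=\{w=0\}$ and the half-turn is $(w,z)\mapsto(-w,z)$. Smooth means $C^\infty$. A convex curve is a closed embedded planar convex curve, and it is strictly convex if it contains no segment. The genus of a non-orientable surface is its number of cross-caps. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on the boundary curves. We pass to subsequences without changing notation.

\section{Twisted maps}
\subsection{Crossing pairs}

\begin{Def}\label{pair}
A union $\Gamma=\Gamma_1\cup\Gamma_2$ of two disjoint smooth strictly convex curves is called a {\em crossing pair} if:
\begin{itemize}
\item The curves lie in distinct planes $\Pi_1$, $\Pi_2$ containing $Z$.
\item Each curve is invariant under the half-turn.
\item The closed flat discs $D_1$, $D_2$ bounded by the curves intersect.
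\end{itemize}
\end{Def}

We fix a crossing pair for the rest of the paper. It has the form
\[ \Gamma_j=\{(\pm r_j(z)e_j,\,z) : a_j\le z\le b_j\}, \]
where $e_1,e_2\in\CC$ are unit vectors with $e_1\ne\pm e_2$. The function $r_j$ is continuous and concave on $[a_j,b_j]$ and vanishes exactly at the endpoints; we extend it by zero to $\RR$. The four numbers $a_j$, $b_j$ are distinct, and
\[ a:=\max(a_1,a_2)<b:=\min(b_1,b_2). \]
The total area of the two discs is
\[ A:=2\int_\RR (r_1+r_2)\,dz. \]

\begin{EG}\label{circles}
Two concentric circles of different radii in distinct planes form an unlinked crossing pair. Two linked circles whose centers lie on the intersection line of their planes form a linked crossing pair. In both cases the angle between the planes is arbitrary.
\end{EG}

\subsection{Twisted maps and their surfaces}
Let $R=[0,\ell]\times[0,1]$ be a rectangle with coordinates $(u,v)$ and interior $R^\circ$. Denote its vertical sides by $V_1$, $V_2$, its bottom side by $H_0$, and its top side by $H_1$. For a finite set $P\subset R^\circ$, let $L_P$ be the flat real line bundle on $R\setminus P$ with monodromy $-1$ around each point of $P$.

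\begin{Def}\label{twisted}
A {\em twisted map} $X=(w,z)$ with {\em branch set} $P$ consists of a continuous section $w$ of $L_P\otimes\CC$ and a continuous function $z:R\to\RR$ satisfying the following conditions.
\begin{enumerate}
\item {\em Harmonicity:} $w$ is harmonic on $R^\circ\setminus P$, $z$ is harmonic on $R^\circ$, and both have finite Dirichlet integral.
\item {\em Axis Condition:} $w=0$ on $H_0\cup H_1$, and the even reflection of $z$ across these sides is harmonic on $(0,\ell)\times\RR/2\ZZ$.
\item {\em Plateau Condition:} On $V_j$, the function $z$ increases weakly from $a_j$ to $b_j$, and $w=\pm r_j(z)e_j$.
\end{enumerate}
\end{Def}

The unit vectors of $L_P$ define a double cover of $R$ branched at $P$, on which $w$ is an odd function. Since its Dirichlet integral is finite, it extends harmonically over the branch points, and it vanishes there. Consequently $|w|$ and $|f(w)|$, for any real linear form $f$ on $\CC$, are continuous on $R$ and subharmonic on $R^\circ$.

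Let $\Sigma$ be the surface obtained from the double cover by identifying the two points over each point of $H_0\cup H_1$. It inherits a conformal structure.

\begin{Lemma}\label{topology}
The surface $\Sigma$ is compact and connected, with two boundary circles. It is an annulus if $P=\emptyset$, and otherwise it is non-orientable of genus $|P|$. The map $X:\Sigma\to\RR^3$ is harmonic, and it maps the boundary circles monotonically onto $\Gamma_1$ and $\Gamma_2$.
\end{Lemma}

\begin{proof}
The two lifts of $V_j$ join to form a boundary circle, and the Plateau Condition gives the last assertion. Across the seams $w$ is continued oddly and $z$ evenly, so $X$ is harmonic there. The Euler characteristic is $(2-|P|)-2=-|P|$. If $P=\emptyset$, then $\Sigma$ is a cylinder. Otherwise the double cover is connected and is oriented by its projection to $R$. This orientation does not extend across the seams, since the projection folds along them.
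\end{proof}

In particular $X(\Sigma)$ lies in the convex hull of $\Gamma$. Let $\sigma_1\ge\sigma_2$ be the singular values of $dX$. The energy and the area of $X$ are
\begin{align*}
E(X)&=\tfrac12\int_\Sigma(\sigma_1^2+\sigma_2^2)=\int_R\big(|X_u|^2+|X_v|^2\big),\\
\Area(X)&=\int_\Sigma\sigma_1\sigma_2=2\int_R|X_u\times X_v|.
\end{align*}
Thus
\begin{equation}\label{defect}
E(X)-\Area(X)=\tfrac12\int_\Sigma(\sigma_1-\sigma_2)^2 .
\end{equation}
We call $X$ \emph{conformal} if this quantity vanishes.

\subsection{Conformal twisted maps}
We recall the boundary regularity theorem for minimal surfaces \cite[Chapter 2]{DHT}. A nonconstant conformal harmonic map, which is continuous up to the boundary and maps it monotonically onto smooth Jordan curves, is smooth up to the boundary. At every interior or boundary point it has, in a conformal coordinate $\zeta$ centered there, an expansion
\[ \partial_\zeta X=\alpha\,\zeta^{k-1}+o(|\zeta|^{k-1}),\qquad \alpha\in\CC^3\setminus\{0\},\quad k\ge1, \]
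and the order $k$ is odd at boundary points.

Hence, if $X$ is a conformal twisted map, every $p\in\RR^3$ has finitely many preimages in $\Sigma$. Let $\Theta(p)$ be the sum of their orders, with boundary points weighted by $1/2$. Let $N$ be a local unit normal and $\nu$ the outward unit conormal along $\Gamma$. The divergence theorem, applied to $\log|X-p|$ outside small neighborhoods of the preimages, gives
\begin{equation}\label{log}
2\pi\Theta(p)+2\int_\Sigma\frac{\langle X-p,N\rangle^2}{|X-p|^4}
=\int_\Gamma\frac{\langle x-p,\nu\rangle}{|x-p|^2}\,ds .
\end{equation}
In this subsection, integrals over $\Sigma$ refer to the induced metric. The next proof is that of \cite{EWW}, specialized to our boundary.

\begin{Prop}\label{embedded}
If $X$ is a conformal twisted map, then $X:\Sigma\to\RR^3$ is a smooth embedding.
\end{Prop}

\begin{proof}
The integral over $\Sigma$ in \eqref{log} is positive. Otherwise $X$ would be a minimal cone, hence planar, whereas $\Gamma$ lies in no plane.

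The right side of \eqref{log} is at most the length of the radial projection of $\Gamma\setminus\{p\}$ to the unit sphere about $p$. Almost every plane through $p$ meets $\Gamma_j$ in at most two points. By Crofton's formula, the projection of $\Gamma_j$ therefore has length at most $2\pi$, and at most $\pi$ if $p\in\Gamma_j$.

If $p\notin\Gamma$, we get $\Theta(p)<2$, so $p$ has at most one preimage, and its order is one. If $p\in\Gamma$, we get $\Theta(p)<3/2$. By monotonicity $p$ has exactly one preimage on $\partial\Sigma$. Its order is odd, so it is one, and there is no interior preimage.
\end{proof}

\begin{Prop}\label{deficit}
A conformal twisted map with $m$ branch points satisfies
\[ A-\Area(X)\ge \frac{c}{(m+1)^4}. \]
\end{Prop}

\begin{proof}
Put $\delta=A-\Area(X)$, and let $n$ be the outward unit conormal of the discs $D_j$ along $\Gamma$. If $p\in Z$ and $x\in\Gamma_j$, then $x-p$ is parallel to $\Pi_j$, so that
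\begin{equation}\label{conormal}
\langle x-p,\nu\rangle=\langle\nu,n\rangle\langle x-p,n\rangle
=\big(1-\tfrac12|\nu-n|^2\big)\langle x-p,n\rangle .
\end{equation}
The divergence theorem gives $2\Area(X)=\int_\Gamma\langle x-p,\nu\rangle$ and $2A=\int_\Gamma\langle x-p,n\rangle$. Take for $p$ the midpoint of $D_1\cap D_2$. Then $\langle x-p,n\rangle\ge c$ on $\Gamma$, and \eqref{conormal} yields
\begin{equation}\label{nu}
\int_\Gamma|\nu-n|^2\,ds\le C\delta .
\end{equation}

Next fix $p\in Z$ outside the convex hull of $\Gamma$. Then $\Theta(p)=0$. Also $\int_{\Gamma_j}\langle x-p,n\rangle|x-p|^{-2}ds=0$, since $\log|x-p|$ is harmonic on $D_j$. By \eqref{log}, \eqref{conormal} and \eqref{nu}, we have $\int_\Sigma\langle X-p,N\rangle^2\le C\delta$. Using two such points $p$ and subtracting, we find that the vertical component $N_z$ of $N$ satisfies
\begin{equation}\label{vertical}
\int_\Sigma N_z^2\le C\delta .
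\end{equation}

There is an open interval $I\subset(a,b)$ of length $\tau=(b-a)/(m+1)$ disjoint from $z(P)$. By Proposition \ref{embedded}, the function $z$ is injective on $H_0$ and on $H_1$. So $z\le a$ on $H_0$ and $z\ge b$ on $H_1$, and the set $z^{-1}(I)\subset R$ avoids the horizontal sides. By the maximum principle, a Jordan curve in this set encloses no point of $P$. Thus $\Sigma$ splits over $z^{-1}(I)$ into two disjoint sheets. Let $\Sigma'$ be one of them. Its image meets each $\Gamma_j$ in a single arc, whose heights range over $I$.

Let $\psi(s)=\dist(s,\RR\setminus I)$, and let $e$ be a unit normal to $\Pi_2$. The function $\langle X,e\rangle$ is harmonic, and $\langle\nabla z,\nabla\langle X,e\rangle\rangle=-N_z\langle N,e\rangle$ since $e$ is horizontal. Hence
\[ \int_{\Sigma'\cap\partial\Sigma}\psi(z)\langle\nu,e\rangle\,ds
=-\int_{\Sigma'}\psi'(z)\,N_z\langle N,e\rangle . \]
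By \eqref{vertical} the right side is at most $C\sqrt\delta$ in absolute value. By \eqref{nu}, replacing $\nu$ by $n$ on the left changes it by at most $C\sqrt\delta$. Now $\langle n,e\rangle=0$ on $\Gamma_2$, while $\langle n,e\rangle\,ds=\pm\langle e_1,e\rangle\,dz$ with a fixed sign on the arc of $\Gamma_1$. We conclude that $|\langle e_1,e\rangle|\,\tau^2/4\le C\sqrt\delta$. Since $\langle e_1,e\rangle\neq0$, this proves the proposition.
\end{proof}

\section{Sweepouts}
\subsection{Equally spaced branch points}
In this subsection $X$ is any twisted map, conformal or not. Put
\[ s_0=\max_{H_0}z\ \ge a,\qquad s_1=\min_{H_1}z\ \le b, \]
and regard the interval $(s_0,s_1)$ as empty if $s_0\ge s_1$. Let $\lambda(s)$ be the integral of $|dw|$ over the level set $\{z=s\}\cap R^\circ$. By the coarea formula,
\begin{equation}\label{coarea}
E(X)\ge\Area(X)\ge2\int_\RR\lambda(s)\,ds .
\end{equation}

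\begin{Lemma}\label{levels}
\begin{enumerate}
\item For every $s\in(s_0,s_1)$, the set $\{z=s\}\cap R^\circ$ is a single open arc containing no critical point of $z$.
\item For almost every $s\in(s_0,s_1)$ and every point $q$ of this arc,
\[ \lambda(s)\ge r_1(s)+r_2(s)-2|w(q)|. \]
\item For almost every $s\notin(s_0,s_1)$, we have $\lambda(s)\ge r_1(s)+r_2(s)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A level set of $z$ in $R^\circ$ is a locally finite graph with no endpoints, and the critical points are its vertices of valence at least four. By the maximum principle, a level set of $z$ in $R$ contains no Jordan curve.

(1) This is Rad\'o's argument. Each of the sets $\{z>s\}$ and $\{z<s\}$ meets $\partial R$ in an arc, so each is connected, by the maximum principle. Choose a properly embedded open arc in $\{z=s\}\cap R^\circ$. The two sets lie on opposite sides of it. Since $z-s$ takes both signs near any interior zero, it has no other zero in $R^\circ$.

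(2), (3) We discard the countably many $s$ which are critical values, belong to $z(P)$, equal some $a_j$ or $b_j$, or are taken more than once on some $V_j$. Since $z$ is real analytic on the open horizontal sides, $\{z=s\}\cap\partial R$ is then finite. Each component of $\{z=s\}\cap R^\circ$ is an arc joining two points of this finite set. As there are no cycles, there are finitely many such arcs.

If $r_j(s)>0$, then $z-s$ changes sign at a point $q_j\in V_j$, so some arc $\gamma_j$ ends at $q_j$. If $s\in(s_0,s_1)$, it is the arc of (1) and joins $q_1$ to $q_2$, which gives (2). Conversely, suppose that an arc joins $V_1$ to $V_2$. The strong maximum principle, applied after reflection on each side of the arc, gives $z<s$ on $H_0$ and $z>s$ on $H_1$. So $s\in(s_0,s_1)$. For all other $s$, therefore, the arcs $\gamma_j$ which exist are distinct and end on horizontal sides, where $w=0$. This gives (3).
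\end{proof}

\begin{Prop}\label{equal}
For every $\delta>0$ there is an $h_0$ with the following property. If $h\ge h_0$ and $X$ is a twisted map with exactly $h$ branch points, at the heights
\[ z_i=a+i\tau,\qquad \tau=\frac{b-a}{h+1},\qquad i=1,\ldots,h, \]
then $E(X)\ge A-\delta$.
\end{Prop}

\begin{proof}
We may assume that $E(X)\le A$. Write $w=w_1+\sqrt{-1}\,w_2$, after rotating $\CC$ so that neither $e_1$ nor $e_2$ is real or imaginary. Fix a small $\eta>0$. Choose $\eps\in(0,\eta)$, independent of $X$ and $h$, such that $|w_1|>\eps$ and $|w_2|>\eps$ at all points of $\Gamma$ with height in $[a+\eta,b-\eta]$. Put
\[ I=(s_0,s_1)\cap(a+\eta,b-\eta),\qquad U=z^{-1}(I)\cap R^\circ . \]

Let $\zeta$ be a holomorphic function on $R^\circ$ with imaginary part $z$. By Lemma \ref{levels}(1), it is injective on $U$. We use it to identify $U$ with an open subset of the strip $S=\RR\times I$. For $k=1,2$, define a function on $S$ by
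\[ f_k=\min(|w_k|,\eps)\ \text{ on } U,\qquad f_k=\eps\ \text{ on } S\setminus U . \]
If $I'\subset I$ is compact, then $\{|w_k|\le\eps,\ z\in I'\}\subset R$ avoids $\partial R$, so it is a compact subset of $U$. Therefore $f_k$ is continuous on $S$, and locally Lipschitz away from the branch points. By conformal invariance,
\[ \int_S\big(|\nabla f_1|^2+|\nabla f_2|^2\big)\le A . \]

Consider the indices $i$ for which $(z_i-\tau/2,z_i+\tau/2)\subset I$. These intervals cover $I$ up to a set of measure $2\tau$. Let $B_i\subset S$ be the open disc of radius $\tau/2$ centered at the branch point $p_i$ of height $z_i$. The discs $B_i$ are disjoint.

The zero set of $f_k$ is a closed, locally finite graph in $S$. Its valence is odd at the branch points, because $w_k$ is odd on the double cover, and even elsewhere. A finite graph cannot have exactly one vertex of odd valence. Hence the component through $p_i$ meets every circle about $p_i$ of radius $\rho<\tau/2$.

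Call such a circle \emph{good} if the integral of $|\nabla f_1|+|\nabla f_2|$ over it is less than $\eps$. Since each $f_k$ vanishes somewhere on the circle, we have $f_1+f_2<\eps$ on almost every good circle. Such a circle lies in $U$, and $|w|<\eps$ on it. Applying Lemma \ref{levels}(2) to its highest and lowest points, we obtain
\begin{equation}\label{good}
\lambda(s)\ge r_1(s)+r_2(s)-2\eps
\end{equation}
for $s=z_i\pm\rho$, apart from a null set of radii. By the Chebyshev and Cauchy--Schwarz inequalities, the measure of the radii which are not good, summed over $i$, is at most
\[ \frac1\eps\int_{\bigcup B_i}\big(|\nabla f_1|+|\nabla f_2|\big)
\le\frac1\eps\Big(\frac{h\pi\tau^2}{4}\Big)^{1/2}(2A)^{1/2}\le\frac{C}{\eps\sqrt h}. \]
Together with Lemma \ref{levels}(3), this shows that \eqref{good} holds outside a set of measure $2\eta+2\tau+C/(\eps\sqrt h)$. By \eqref{coarea},
\[ E(X)\ge A-C\Big(\eta+\tau+\frac1{\eps\sqrt h}\Big). \]
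It remains to choose first $\eta$ small and then $h$ large.
\end{proof}

\subsection{Families of twisted maps}
We unfold one half of each disc into a plane, and obtain the domain
\[ \Omega=\{(u,v)\in\RR^2: -r_1(v)<u<r_2(v)\}, \]
of area $A/2$. Its boundary is a piecewise smooth Jordan curve with four corners, of angles $\pi/2$ or $3\pi/2$. It consists of two curved sides and two segments of the line $u=0$. The segment $J=\{0\}\times(a,b)$ cuts $\Omega$ into two halves. Define $X^0=(w^0,z^0)$ on $\overline\Omega$ by
\[ w^0=ue_1\ \ (u\le0),\qquad w^0=ue_2\ \ (u\ge0),\qquad z^0=v . \]

Fix $h\ge1$, and let $\Delta$ be the open simplex of points $t=(t_1,\ldots,t_h)$ with
\[ a=:t_0<t_1<\cdots<t_h<t_{h+1}:=b . \]
For $t\in\Delta$, let $\cH_t$ be the affine space of pairs
\[ (w,z)\in W^{1,2}(\Omega\setminus J,\CC)\times W^{1,2}(\Omega,\RR) \]
such that:
\begin{itemize}
\item The two traces of $w$ on $\{0\}\times(t_i,t_{i+1})$ differ by the factor $(-1)^i$.
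\item $w=w^0$ on $\partial\Omega$, and $z=z^0$ on the two curved sides.
\end{itemize}
The first condition says that $w$ is a section of a flat line bundle with monodromy $-1$ around each $(0,t_i)$. Since $w^0$ vanishes on $J$, we have $X^0\in\cH_t$ for all $t$.

By a \emph{metric} we mean a bounded measurable field $g$ on $\Omega$ of positive definite symmetric $2\times2$ matrices of determinant one. If $G$ denotes the Gram matrix of $X_u$, $X_v$, we put
\[ E_g(X)=\int_\Omega\tr(g^{-1}G),\qquad \Area(X)=2\int_\Omega\sqrt{\det G}. \]

\begin{Def}\label{sweepout}
An {\em $h$-sweepout} is a uniformly bounded family of metrics $(g_t)_{t\in\Delta}$ which is continuous as a map from $\Delta$ to $L^1$. We denote by $X_t=(w_t,z_t)$ the unique minimizer of $E_{g_t}$ in $\cH_t$. The {\em width} is
\[ W_h=\inf_{(g_t)}\ \sup_{t\in\Delta}E_{g_t}(X_t), \]
where the infimum is over all $h$-sweepouts.
\end{Def}

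\begin{Lemma}\label{family}
Every $h$-sweepout has the following properties.
\begin{enumerate}
\item The gradient of $X_t$ depends continuously on $t$ in $L^2$.
\item The functions $z_t$ are equicontinuous on $\overline\Omega$, and depend continuously on $t$ in the uniform norm.
\item After a change of variables, $X_t$ is a twisted map of energy $E_{g_t}(X_t)$ and area $\Area(X_t)$. It has $h$ branch points, at the heights $z_t(0,t_i)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For $t'$ near $t$, choose compactly supported diffeomorphisms $\phi$ of $\Omega$ which preserve $J$, take $(0,t_i)$ to $(0,t_i')$, and tend to the identity in $C^1$ as $t'\to t$. Then $X_{t'}\circ\phi$ minimizes $E_{g'}$ in $\cH_t$, where the metrics $g'$ are uniformly bounded and tend to $g_t$ in measure. Subtracting the two Euler--Lagrange equations gives
\[ \|\nabla(X_{t'}\circ\phi-X_t)\|_{L^2}\le C'\,\|(g'^{-1}-g_t^{-1})\nabla X_t\|_{L^2}, \]
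where $C'$ depends on the sweepout. The right side tends to zero by dominated convergence.

(2) Map $\overline\Omega$ to a square by a bi-Lipschitz map which takes sides to sides, and reflect evenly across the images of the two segments. Then $z_t$ solves a uniformly elliptic equation in divergence form on a cylinder, with fixed Lipschitz boundary values. By the De Giorgi--Nash estimate \cite[Theorem 8.29]{GT}, such solutions are uniformly H\"older continuous up to the boundary. Together with (1), this gives (2).

(3) By the measurable Riemann mapping theorem \cite{Ah}, there is a homeomorphism from $\overline\Omega$ onto some rectangle $R$ which is quasiconformal on $\Omega$ and conformal with respect to $g_t$. It can be chosen to take the curved sides to $V_1$, $V_2$, and the lower and upper segments to $H_0$, $H_1$. This change of variables preserves the Sobolev classes and the area, and turns $E_{g_t}$ into $E$. The minimizer is therefore harmonic, and $z$ satisfies the Neumann condition on $H_0\cup H_1$. The Dirichlet data come from the continuous map $X^0$, so they are attained continuously, and they satisfy the Plateau Condition.
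\end{proof}

\subsection{Properties of the width}

\begin{Prop}\label{width}
We have $W_h<A$ for every $h$, and $W_h\to A$ as $h\to\infty$.
\end{Prop}

\begin{proof}
Put $\tau=(b-a)/(h+1)$. For the first assertion, let every $g_t$ be the Euclidean metric, so that $X^0$ has energy $A$. Given $t$, one of the intervals $(t_i,t_{i+1})$ has length at least $\tau$. The corresponding midpoint on $J$ is the center of a disc in $\Omega$ which avoids all the points $(0,t_k)$, and whose radius $\rho>0$ can be taken independent of $t$. In a flat trivialization over this disc, $w^0$ equals $ue_1$ on one half and $\pm ue_2$ on the other. This function is not harmonic, since $e_1\ne\pm e_2$. By scaling, its harmonic replacement on the disc lowers the energy by at least $c\rho^2$. Hence $W_h\le A-c\rho^2$.

For the second assertion, take any $h$-sweepout and consider the continuous map
\[ \Phi:\Delta\to\RR^h,\qquad \Phi(t)=\big(z_t(0,t_1),\ldots,z_t(0,t_h)\big). \]
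The points $(0,a)$ and $(0,b)$ are endpoints of curved sides, so $z_t(0,a)=a$ and $z_t(0,b)=b$. By Lemma \ref{family}(2), there is a $\kappa\in(0,\tau)$ such that, for $0\le i\le h$,
\[ t_{i+1}-t_i=\kappa\quad\Longrightarrow\quad z_t(0,t_{i+1})-z_t(0,t_i)<\tau . \]
Let $\Delta_\kappa\subset\Delta$ be the closed simplex on which $t_{i+1}-t_i\ge\kappa$ for all $i$. It contains $t^*=(a+\tau,\ldots,a+h\tau)$ in its interior. On $\partial\Delta_\kappa$, the straight-line homotopy from the identity to $\Phi$ avoids $t^*$, because one of the gaps stays less than $\tau$. By Brouwer degree, $\Phi(t)=t^*$ for some $t$.

By Lemma \ref{family}(3), Proposition \ref{equal} applies to this $X_t$. Thus $W_h\ge A-\delta$ for $h\ge h_0(\delta)$.
\end{proof}

\begin{Prop}\label{almost}
For each $h$ there is a sequence of twisted maps $X_n$, each with $h$ branch points, such that $E(X_n)\to W_h$ and $\Area(X_n)\to W_h$.
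\end{Prop}

\begin{proof}
We claim that $\sup_t\Area(X_t)\ge W_h$ for every $h$-sweepout. Let $G_t$ be the Gram matrix of $X_t$, and put $T_t=\tr(g_t^{-1}G_t)$. For $0<\eta<1$, define
\[ \hat g_t=G_t+\eta(1+T_t)g_t,\qquad g_t'=\hat g_t/\sqrt{\det\hat g_t}. \]
Since $\eta(1+T_t)g_t\le\hat g_t\le2(1+T_t)g_t$, the metrics $g'_t$ are uniformly bounded. By Lemma \ref{family}(1), they depend continuously on $t$ in measure, and hence in $L^1$. So they form an $h$-sweepout.

From $G_t\le\hat g_t$ and $\det\hat g_t\le\det G_t+2\eta(1+T_t)^2$, we obtain
\[ E_{g'_t}(X_t)\le2\int_\Omega\sqrt{\det\hat g_t}
\le\Area(X_t)+2\sqrt{2\eta}\,\big(A/2+E_{g_t}(X_t)\big). \]
The minimum of $E_{g'_t}$ on $\cH_t$ is at most the left side, and $E_{g_t}(X_t)\le E_{g_t}(X^0)$ is bounded in $t$. Taking the supremum over $t$ and letting $\eta\to0$ proves the claim.

Now choose a sweepout whose energies are at most $W_h+1/n$. By the claim, some $X_t$ has area at least $W_h-1/n$. Let $X_n$ be the corresponding twisted map, and recall that area is at most energy.
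\end{proof}

\section{Compactness}
\subsection{Preliminary results}
We begin with an analogue of the Douglas condition: below the area of the two discs, neither the rectangle nor the boundary values can degenerate.

\begin{Lemma}\label{douglas}
Let $\delta>0$. For the twisted maps with $E(X)\le A-\delta$, the lengths $\ell$ lie in a compact subset of $(0,\infty)$, and the functions $z|_{V_j}$ on $[0,1]$ are equicontinuous.
\end{Lemma}

\begin{proof}
Choose $\eps>0$, less than $\max r_1$ and $\max r_2$, such that
\[ 2\sum_{j}\int_\RR\max(r_j-\eps,0)\,dz>A-\delta . \]
We claim that $V_1$ and $V_2$ are joined in $R$ by a path on which $|w|>\eps$.

By concavity of $r_j$, the set $V_j\cap\{|w|>\eps\}$ is an interval. Let $U_j$ be the component of $\{|w|>\eps\}\subset R$ containing it, and suppose that $U_1\ne U_2$. The map $R\to\RR^2$ which equals $(|w|,z)$ on $U_j$ and $(\eps,z)$ elsewhere is continuous. On $\partial R$ it traces the arc $\{(r,z):r=r_j(z)>\eps\}$ once, and otherwise stays on the line $r=\eps$. Hence the image of $U_j$ covers the region $\{\eps<r<r_j(z)\}$. The map $(w,z)\mapsto(|w|,z)$ does not increase area. So $\Area(X)>A-\delta$, a contradiction. This proves the claim.

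Every vertical segment of $R$ meets the path and ends where $w=0$, so $E(X)\ge\eps^2\ell$. Almost every horizontal segment lifts to a path joining $\Gamma_1$ to $\Gamma_2$, so $E(X)\ge\dist(\Gamma_1,\Gamma_2)^2/\ell$. This proves the first assertion.

Let $q\in V_j$ and let $\eta>0$ be small. By the Courant--Lebesgue argument (the Cauchy--Schwarz inequality in polar coordinates), there is a radius $\rho\in(\eta,\sqrt\eta)$ such that the arc $\gamma=R\cap\partial B_\rho(q)$ avoids $P$ and
\[ \int_\gamma|dX|\le\omega(\eta):=\big(4\pi A/|\log\eta|\big)^{1/2}. \]
If $q$ is not a corner, both ends of $\gamma$ lie on $V_j$. By monotonicity, $z$ then oscillates by at most $\omega(\eta)$ on $V_j\cap B_\eta(q)$.

Suppose that $q$ is the lower corner of $V_j$. Then $\gamma$ joins $H_0$ to a point $q'\in V_j$, so $|w|\le\omega(\eta)<\eps$ on $\gamma$. The path of the claim cannot cross $\gamma$, so it starts above $q'$. Hence $z(q')$ lies in the component of $[a_j,b_j]\cap\{r_j\le\omega(\eta)\}$ which contains $a_j$. This component shrinks to $a_j$ as $\eta\to0$, which gives equicontinuity at $q$. The upper corner is treated in the same way.
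\end{proof}

\begin{Lemma}\label{tube}
Let $X_n:\Sigma_n\to\RR^3$ be twisted maps with $E(X_n)\le A$ and $E(X_n)-\Area(X_n)\to0$. Suppose that the push-forwards by $X_n$ of the energy measures $\frac12|dX_n|^2$ converge weakly to a measure $\mu$ on $\RR^3$. Then $\mu(\Gamma)=0$, and $\mu(\Lambda)=0$ for every straight line $\Lambda$.
\end{Lemma}

\begin{proof}
Let $\Lambda$ be either $\Gamma$ or a line, and let $d$ be the distance to $\Lambda$. Let $\chi\ge0$ be a smooth cutoff function. If $\Lambda=\Gamma$, we take $\chi$ supported in a tubular neighborhood and equal to $1$ near $\Gamma$. If $\Lambda$ is a line, we take $\chi$ compactly supported in $\RR^3\setminus\Gamma$ and equal to $1$ near a given compact subset of $\Lambda\setminus\Gamma$. Constants in this proof may depend on $\chi$.

Let $Q$ be the orthogonal projection onto the normal plane of $\Lambda$ at the nearest point. The Hessian of $d^2/2$ is $Q+O(d)$. So, on the support of $\chi$, the function $\psi=\sqrt{d^2+\eps^2}$ satisfies
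\[ |\nabla\psi|\le1,\qquad \nabla^2\psi\ge\eps^2\psi^{-3}Q-C . \]
The vector field $\xi=\chi\nabla\psi$ vanishes on $\Gamma$. Since $X_n$ is harmonic and has finite energy,
\[ 0=\int_{\Sigma_n}\langle dX_n,d(\xi\circ X_n)\rangle
\ge\int_{\Sigma_n}\Big((\chi\eps^2\psi^{-3})(X_n)\,|Q\,dX_n|^2-C|dX_n|^2\Big). \]
As the kernel of $Q$ is a line, $|Q\,dX_n|^2\ge\sigma_2^2$. Let $O_\eps$ be the interior of the set $\{d<\eps,\ \chi=1\}$. On it $\eps^2\psi^{-3}\ge1/(3\eps)$, and therefore
\[ \int_{X_n^{-1}(O_\eps)}\sigma_2^2\le C\eps . \]
Now $|dX_n|^2\le3\sigma_2^2+2(\sigma_1-\sigma_2)^2$, so \eqref{defect} gives $\mu(O_\eps)\le C\eps$. Letting $\eps\to0$, we find that $\mu(\Gamma)=0$, and that $\mu(\Lambda\setminus\Gamma)=0$ for every line $\Lambda$.
\end{proof}

\subsection{Limits of twisted maps}
In a sequence of twisted maps, branch points may collide or run into the boundary. We show that no energy is lost when this happens, provided that the maps are nearly conformal.

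\begin{Prop}\label{compact}
Let $X_n=(w_n,z_n)$ be twisted maps with $h$ branch points, such that $E(X_n)$ and $\Area(X_n)$ both tend to $W<A$. Then there is a conformal twisted map with at most $h$ branch points and area $W$.
\end{Prop}

\begin{proof}
\emph{The limit map.}
By Lemma \ref{douglas}, we may assume that the rectangles converge to a rectangle $R$, and that the functions $z_n|_{V_j}$ converge uniformly. We identify the rectangles with $R$ by horizontal stretchings, which tend to the identity. By the maximum principle on the cylinder, $z_n$ converges uniformly on $R$ to a function $z$ which satisfies the requirements of Definition \ref{twisted}.

We may also assume that the branch points converge. Let $F\subset R$ be the set of their limits, so that $|F|\le h$. Near any point of $R\setminus F$, the line bundles are trivial for large $n$. In flat trivializations the $w_n$ are uniformly bounded harmonic functions. Their values on $\partial R$ are equicontinuous, because the sign in the Plateau Condition is constant on the interval where $r_j(z_n)>0$. After passing to a subsequence, the transition signs between trivializations are independent of $n$, and $w_n$ converges to a section $w$ of a flat line bundle on $R\setminus F$. The convergence is locally uniform on $R\setminus F$ and smooth on $R^\circ\setminus F$. The section $w$ is bounded and harmonic, with finite Dirichlet integral.

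Let $P$ be the set of points of $F\cap R^\circ$ at which the monodromy is $-1$. At the other points of $F\cap R^\circ$, the singularity of $w$ is removable. Near a point $q\in F\cap\partial R$ the bundle is trivial, and the boundary values of $w$ are continuous except for a possible change of sign at $q$. A jump is incompatible with a finite Dirichlet integral. So the boundary values are continuous, and the bounded harmonic function $w$ extends continuously to $q$.

Thus $X=(w,z)$ is a twisted map with branch set $P$. By Fatou's lemma and \eqref{defect}, it is conformal and $E(X)\le W$.

\medskip
\emph{No loss of energy.}
For $q\in F$, let $\Lambda_q$ be a horizontal line through $(0,z(q))$ which contains the points $(\pm w(q),z(q))$. Put
\[ K=\Gamma\cup Z\cup\bigcup_{q\in F}\Lambda_q, \]
and let $K_\eps$ be the closed $\eps$-neighborhood of $K$. Both sets are invariant under the half-turn. We claim that there is an open neighborhood $O$ of $\partial R\cup F$ in $R$ such that $X_n(O)\subset K_\eps$ for all large $n$.

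Near a point of $\partial R\setminus F$, this follows from uniform convergence, since $X(\partial R)\subset\Gamma\cup Z$. For $q\in F$, let $f$ be a real linear form on $\CC$, of norm one, which vanishes on the direction of $\Lambda_q$. Then $f(w(q))=0$. If $\rho$ is small and $n$ is large, we have $|f(w_n)|<\eps/2$ on the boundary of $R\cap B_\rho(q)$. Here we use the convergence of $w_n$ on the circular part, and the uniform convergence of $|f(w_n)|$ on $\partial R$. Since $|f(w_n)|$ is subharmonic, the same bound holds throughout $R\cap B_\rho(q)$. We may also assume that $|z_n-z(q)|<\eps/2$ there. This proves the claim.

Outside $O$ the convergence is smooth. With $\mu$ as in Lemma \ref{tube}, it follows that
\[ W\le E(X)+\mu(K_\eps). \]
By that lemma, $\mu(K_\eps)\to\mu(K)=0$ as $\eps\to0$. Hence $\Area(X)=E(X)=W$.
\end{proof}

We can now assemble the proof of the main theorem.

\begin{Thm}\label{main}
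Let $\Gamma$ be a crossing pair. For every $h\ge1$ there is a compact connected smoothly embedded minimal surface $M_h\subset\RR^3$ with boundary $\Gamma$, area $W_h<A$, and genus $m_h\le h$. It is non-orientable if $m_h\ge1$, and
\[ \lim_{h\to\infty}m_h=\infty . \]
\end{Thm}

\begin{proof}
By Propositions \ref{width}, \ref{almost} and \ref{compact}, there is a conformal twisted map $X$ of area $W_h$ with $m_h\le h$ branch points. Put $M_h=X(\Sigma)$. It is embedded by Proposition \ref{embedded}, and its topology is given by Lemma \ref{topology}. By Proposition \ref{deficit},
\[ (m_h+1)^4\ge\frac{c}{A-W_h}, \]
and the right side tends to infinity by Proposition \ref{width}.
\end{proof}

\begin{Cor}
Each pair of round circles in Example \ref{circles} bounds embedded minimal surfaces of infinitely many topological types.
\end{Cor}

\section{The large genus limit}\label{limit}
\subsection{Convergence to the discs}

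\begin{Prop}
As $h\to\infty$, the surfaces $M_h$ converge to $D_1\cup D_2$ as varifolds, with multiplicity one.
\end{Prop}

\begin{proof}
The areas and first variations of the $M_h$ are bounded. By Allard's compactness theorem \cite{Si}, every subsequence has a further subsequence converging to an integral varifold $V$, supported in the convex hull of $\Gamma$. By \eqref{nu}, the conormals of $M_h$ converge in $L^2(\Gamma)$ to those of the discs. Hence the sum $V'$ of $V$ and the two planar regions $\Pi_j\setminus D_j$ is stationary in $\RR^3$.

Outside the convex hull of $\Gamma$, the varifold $V'$ coincides with $\Pi_1\cup\Pi_2$. At a point $p\in Z$ outside this hull, its density is therefore $2$, which is also its density at infinity. By the equality case of the monotonicity formula \cite{Si}, $V'$ is a cone with vertex $p$. So $V'=\Pi_1\cup\Pi_2$, and $V=D_1\cup D_2$.
\end{proof}

\subsection{Two conjectures}
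The proof allows branch points to disappear in the limit, so it gives $m_h\le h$ rather than equality. We expect that none disappear, which would give the following statement.

\begin{Conj}
Every crossing pair bounds an embedded non-orientable minimal surface of each genus $m\ge1$.
\end{Conj}

Proposition \ref{embedded} uses only the convexity of the two curves. The half-turn enters the rest of the argument, notably the lower bound for the width, but we do not expect it to be needed for the conclusion.

\begin{Conj}
Let $\Gamma_1$, $\Gamma_2$ be disjoint smooth convex curves in distinct planes, whose open flat discs intersect. Then $\Gamma_1\cup\Gamma_2$ bounds embedded minimal surfaces of unbounded genus.
\end{Conj}

\begin{thebibliography}{99}

\bibitem{Ah} L.~V. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

\bibitem{Al} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. \textbf{101} (1975), 418--446.

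\bibitem{BK} J.~Bernstein and D.~Ketover, \emph{Minimal equatorial fillings}, arXiv:2609.26701.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II, \emph{Width and finite extinction time of Ricci flow}, Geom. Topol. \textbf{12} (2008), 2537--2586.

\bibitem{Co} R.~Courant, \emph{Dirichlet's principle, conformal mapping, and minimal surfaces}, Interscience, 1950.

\bibitem{DHT} U.~Dierkes, S.~Hildebrandt, and A.~J. Tromba, \emph{Regularity of minimal surfaces}, Grundlehren Math. Wiss. 340, Springer, 2010.

\bibitem{EWW} T.~Ekholm, B.~White, and D.~Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. \textbf{155} (2002), 209--234.

\bibitem{Gh} M.~Ghomi, \emph{Open problems in geometry of curves and surfaces}, problem list, Georgia Institute of Technology, 2019.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

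\bibitem{GH} R.~Gulliver and S.~Hildebrandt, \emph{Boundary configurations spanning continua of minimal surfaces}, Manuscripta Math. \textbf{54} (1986), 323--347.

\bibitem{JS} J.~Jost and M.~Struwe, \emph{Morse--Conley theory for minimal surfaces of varying topological type}, Invent. Math. \textbf{102} (1990), 465--499.

\bibitem{Ka} N.~Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.

\bibitem{MP} W.~H. Meeks III and J.~P\'erez, \emph{A survey on classical minimal surface theory}, Univ. Lecture Ser. 60, Amer. Math. Soc., 2012.

\bibitem{MW} W.~H. Meeks III and B.~White, \emph{The space of minimal annuli bounded by an extremal pair of planar curves}, Comm. Anal. Geom. \textbf{1} (1993), 415--437.

\bibitem{Mo} F.~Morgan, \emph{A smooth curve in $\RR^3$ bounding a continuum of minimal manifolds}, Arch. Rational Mech. Anal. \textbf{75} (1981), 193--197.

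\bibitem{Sc} R.~M. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem{Sh} M.~Shiffman, \emph{On surfaces of stationary area bounded by two circles, or convex curves, in parallel planes}, Ann. of Math. \textbf{63} (1956), 77--90.

\bibitem{Si} L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{Tr} M.~Traizet, \emph{On minimal surfaces bounded by two convex curves in parallel planes}, Comment. Math. Helv. \textbf{85} (2010), 39--71.

\bibitem{Zh} X.~Zhou, \emph{On the existence of min-max minimal surface of genus $g\ge2$}, Commun. Contemp. Math. \textbf{19} (2017), 1750041.

\end{thebibliography}

\end{document}
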